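\documentclass[reqno,twoside,11pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb, esint, amsthm}

\newcommand{\sym}{\mathrm{sym}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Riem}{\mathrm{Riem}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ct}{\mathbin{\llcorner}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[H\"older solutions in codimension up to $d-2$]
{The Monge-Amp\`ere system and isometric immersions in codimension up to
$d-2$: regularity, obstructions and rigidity below $\mathcal{C}^{1,1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{AMS classification: 35J96, 53C42, 53C24}

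\begin{abstract}
We study $\mathcal{C}^{1,\alpha}$ isometric immersions and weak solutions of the
Monge-Amp\`ere system in dimension $d$ and codimension $k\leq d-2$. Under an
algebraic nondegeneracy condition on the curvature, we prove that there is
$\alpha<1$ for which all such solutions are $\mathcal{C}^{1,1}$ and obey the Gauss
equations. Consequently, a negatively curved metric, or a generic metric in dimension
$d\geq 4$, has no local $\mathcal{C}^{1,\alpha}$ isometric immersion into $\R^{2d-2}$
when $\alpha$ is close to $1$. Hyperbolic space shows that the dimension $2d-2$ is
optimal in the first case. For $k\leq d-3$, a generic smooth submanifold is locally
rigid among $\mathcal{C}^{1,\alpha}$ isometric immersions. The proofs rest on a
multiscale estimate for nearly closed currents with thin support.
\end{abstract}

\maketitle

\section{Introduction}

Let $\omega\subset\R^d$ be open. For a symmetric bilinear map $h$ on $\R^d$ with
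values in a Euclidean space, we write:
$$\mathcal{G}(h)(X,Y,\xi,\eta)=\langle h(X,\xi),h(Y,\eta)\rangle-
\langle h(X,\eta),h(Y,\xi)\rangle.$$
The Monge-Amp\`ere system of \cite{lew_conv}, in dimension $d$ and codimension $k$, reads:
\begin{equation}\label{MA}
\mathfrak{Det}\,\nabla^2v\doteq\mathcal{G}(\nabla^2v)=F_A\quad\mbox{ in }\;\omega,
\qquad\mbox{for }\; v:\omega\to\R^k,
\end{equation}
where $A:\omega\to\R^{d\times d}_\sym$ is a given smooth field and:
$$(F_A)_{ijst}=\partial_{js}A_{it}+\partial_{it}A_{js}-\partial_{is}A_{jt}-\partial_{jt}A_{is}.$$
A field $v$ of class $\mathcal{C}^1$ is a \emph{weak solution} if there is $w$ of class
$\mathcal{C}^1$ with:
\begin{equation}\label{VK}
\frac12(\nabla v)^T\nabla v+\sym\nabla w=A.
\end{equation}
This is the small slope version of the isometric immersion system for a smooth metric $g$:
\begin{equation}\label{II}
(\nabla u)^T\nabla u=g\quad\mbox{ in }\;\omega,\qquad\mbox{for }\; u:\omega\to\R^{d+k},
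\end{equation}
and (\ref{MA}) corresponds to the Gauss equations $\mathcal{G}(h)=\Riem(g)$ for the
second fundamental form $h$ of $u$.

\medskip

\noindent For smooth solutions in low codimension, the Gauss equations give
nonexistence \cite{Cartan, Otsuki, AK} and uniqueness \cite{Allen, BBG}. Convex
integration produces $\mathcal{C}^{1,\alpha}$ solutions to which neither conclusion
applies. Inauen and Lewicka \cite{IL} reached every $\alpha<1-1/\sqrt5$ for (\ref{VK})
with $d=2$, $k=3$. By now \emph{full flexibility}, meaning every $\alpha<1$, is known for
$k\geq d(d-1)/2+1$, see \cite{CHIL}. One therefore wants to know in which codimensions
the Gauss equations still govern solutions that are less regular than $\mathcal{C}^{1,1}$.

We show that they do so, at nondegenerate curvature, in the whole range:
$$k\leq d-2.$$
The nondegeneracy condition says that the Gauss equations have no solutions at
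infinity. Let $\mathcal{R}_d$ be the space of algebraic curvature tensors on $\R^d$.

\begin{definition}\label{def_gen}
A \emph{generalized solution} for $R\in\mathcal{R}_d$ in codimension $k$ is a
$d$-dimensional linear subspace $P\subset\R^d\times\R^{k\times d}$ such that for all
$(X,\Pi),(Y,\Pi')\in P$ and $\xi,\eta\in\R^d$:
\begin{equation}\label{gen}
\Pi Y=\Pi'X,\qquad
\langle\Pi\xi,\Pi'\eta\rangle-\langle\Pi\eta,\Pi'\xi\rangle=R(X,Y,\xi,\eta).
\end{equation}
It is \emph{singular} if its projection to $\R^d$ is not onto. The tensor $R$ is
\emph{$k$-nondegenerate} if it has no singular generalized solution in codimension $k$.
\end{definition}

\noindent The generalized solutions which are not singular are exactly the graphs
$\{(X,h(X,\cdot))\}$ of the symmetric maps $h$ with $\mathcal{G}(h)=R$. These notions do
not depend on the choice of basis in $\R^d$. Our main result is a regularity theorem.

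\begin{theorem}\label{th_reg}
Let $x_0\in\omega$ and assume that $\Riem(g)(x_0)$ is $k$-nondegenerate. Then there exist
$\alpha<1$, $C>0$ and a neighbourhood $\omega_0$ of $x_0$ with the following property.
Every $\mathcal{C}^{1,\alpha}_{loc}$ solution $u$ of (\ref{II}) on an open subset of
$\omega_0$ belongs to $\mathcal{C}^{1,1}_{loc}$, and almost everywhere:
$$|\nabla^2u|\leq C,\qquad \mathcal{G}(h)=\Riem(g).$$
If $F_A(x_0)$ is $k$-nondegenerate, the same holds for weak solutions $v$ of (\ref{MA}),
with the conclusion that $|\nabla^2v|\leq C$ and $\mathcal{G}(\nabla^2v)=F_A$ almost everywhere.
\end{theorem}

\noindent The first consequence is an obstruction to local solvability.

\begin{theorem}\label{th_obs}
For each $d\geq4$ there is a closed set $\Sigma_d\subset\mathcal{R}_d$ of measure zero
such that the following holds. Assume that $R=\Riem(g)(x_0)$ satisfies one of:
\begin{itemize}
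\item[(i)] $d\geq3$ and all sectional curvatures of $R$ are negative,
\item[(ii)] $d\geq4$ and $R\notin\Sigma_d$.
\end{itemize}
Then there exist $\alpha<1$ and a neighbourhood of $x_0$, no nonempty open subset of
which has a $\mathcal{C}^{1,\alpha}$ isometric immersion into $\R^{2d-2}$. If
$R=F_A(x_0)$ satisfies (i) or (ii), the same is true of $\mathcal{C}^{1,\alpha}$ weak
solutions of (\ref{MA}) with $k\leq d-2$.
\end{theorem}

\noindent Case (i) extends the theorem of Cartan \cite{Cartan} and Otsuki \cite{Otsuki}
below $\mathcal{C}^{1,1}$. Its dimension is optimal, since hyperbolic space has smooth
local isometric immersions into $\R^{2d-1}$. At a fixed point, condition (ii) is open and
dense in the space of smooth metrics. Hence, for $d\geq4$ and a residual set of metrics,
no nonempty open subset of $\omega$ has an isometric immersion into $\R^{2d-2}$ that is
$\mathcal{C}^{1,\alpha}$ for all $\alpha<1$.

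The second consequence is local rigidity. It involves no convexity assumption.

\begin{theorem}\label{th_rig}
Let $1\leq k\leq d-3$. There is an open, dense, $GL(d)\times O(k)$-invariant set
$\mathcal{U}$ of symmetric bilinear maps $\R^d\times\R^d\to\R^k$ such that the following holds.
\begin{itemize}
\item[(i)] Let $\bar u$ be a smooth solution of (\ref{II}) whose second fundamental form
at $x_0$ lies in $\mathcal{U}$. Then there exist $\alpha<1$ and a neighbourhood
$\omega_0$ of $x_0$ such that every $\mathcal{C}^{1,\alpha}_{loc}$ solution of (\ref{II})
on a connected open subset of $\omega_0$ equals $Q\bar u+c$, with $Q\in O(d+k)$ and
$c\in\R^{d+k}$.
\item[(ii)] Let $\bar v$ be a smooth solution of (\ref{MA}) with
$\nabla^2\bar v(x_0)\in\mathcal{U}$. Then, in the same sense, every
$\mathcal{C}^{1,\alpha}_{loc}$ weak solution is the sum of $Q\bar v$, with $Q\in O(k)$,
and an affine map.
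\end{itemize}
\end{theorem}

\noindent Some hypothesis is needed in Theorem \ref{th_reg}. Indeed, a smooth solution in
codimension $k-1$ may be composed with a cylinder over a planar curve that is
$\mathcal{C}^{1,\alpha}$ for all $\alpha<1$ and not $\mathcal{C}^{1,1}$. The theorem says
nothing for $k\geq d-1$, because then the span of $(e_d,0)$ and of
$(0,e_i\otimes e_i)$, $i<d$, is a singular solution for every $R$. Finally, our exponent
$\alpha$ depends on the curvature and is not explicit. We do not determine the critical
H\"older exponent in any codimension.

\subsection{Flexibility in \cite{lew_conv, IL, CHIL}.}
Put $d_*=d(d+1)/2$. The system (\ref{VK}) is flexible for $\alpha<1/(1+2d_*/k)$ by
\cite{lew_conv}, and so is (\ref{II}) by \cite{LL}. For $k=1$, the range
$\alpha<1/3$ was reached in \cite{CHI, CHI2} when $d=2$, and $\alpha<1/(2d-1)$ in
\cite{In} for all $d$. For $d=2$, the result of \cite{IL} was followed by full flexibility
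in codimension two, see \cite{lew_full} and the references there. This was extended in
\cite{CHIL} to $k=d_*-d+1$, and a general passage from (\ref{VK}) to (\ref{II}) is given
in \cite{IL2}. In particular, every smooth metric has local $\mathcal{C}^{1,\alpha}$
isometric immersions into $\R^{d_*+1}$ for all $\alpha<1$. By Theorem \ref{th_obs}, the
least target dimension with this property lies between $2d-1$ and $d_*+1$.

\subsection{Rigidity in \cite{Bor, CDS, lewpak}.}
Borisov \cite{Bor} proved that closed, positively curved surfaces in $\R^3$ are rigid in
$\mathcal{C}^{1,\alpha}$ for $\alpha>2/3$. The proof of Conti, De Lellis and
Sz\'ekelyhidi \cite{CDS} computes the degree of the Gauss map by means of a quadratic
commutator estimate. Related results cover the Monge-Amp\`ere equation \cite{lewpak},
flat surfaces \cite{DP} and Sobolev classes \cite{NN}. These concern $d=2$, $k=1$. In
arbitrary codimension, the Levi-Civita connection is preserved for $\alpha>1/2$
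\cite{DI, CI}, the exponent proposed as critical in \cite{Gro2}. That fact constrains
boundary values, but it gives neither interior regularity nor uniqueness.

\subsection{The method of this paper.}
As in Fu's theory of Monge-Amp\`ere functions \cite{Fu}, we regard the graph of
$\nabla v$ as a $d$-dimensional current. The Gauss equations become a \emph{linear}
constraint on its tangent $d$-vectors, and the commutator estimate of \cite{CDS} shows that
the graphs of the mollifications of $\nabla v$ satisfy this constraint approximately, in
a weak sense. Linear constraints of this kind underlie Gromov's estimates for H\"older
maps into Carnot groups \cite{Gro1}. Here they do not suffice: weak limits average the
tangent $d$-vectors, whereas Definition \ref{def_gen} only concerns simple $d$-vectors.

We recover the nonlinear information as follows. Where averaging at some scale causes
almost no cancellation, the direction of the current is almost constant. If this direction
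is not simple, then the current, having no boundary, is almost invariant along $d+1$
directions. This cannot persist through many scales, because the graph of a
$\mathcal{C}^{0,\alpha}$ map has dimension at most $d/\alpha$. Neither can cancellation
persist, because the mass of the graph mollified at scale $l$ is at most
$Cl^{-d(1-\alpha)}$. What remains are the simple directions, which by nondegeneracy have
bounded slope.

The link between the direction of a measure with a differential constraint and its
dimension comes from \cite{DR, ADHR}. The alternative between cancellation and spreading
is modelled on the convex and flat atoms of \cite{ASW}, see also \cite{Sto}. Those works
treat finite measures, while our currents have no uniform mass bound. We use instead a
family of weights built from the measure on the graph, and an average over this family
yields a bound that is uniform in the number of scales.

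\subsection{The organization of the paper.}
Section \ref{sec_prep} contains the mollification bounds and the estimate on a single
scale. In section \ref{sec_multi} the latter is iterated. Theorem \ref{th_reg} is proved
in section \ref{sec_reg}. Sections \ref{sec_obs} and \ref{sec_rig} analyze the algebraic
equations (\ref{gen}) and deduce Theorems \ref{th_obs} and \ref{th_rig}.

\subsection{Notation.}
We write $\Lambda_d=\Lambda_d\R^n$ for the space of $d$-vectors with its Euclidean norm.
A $d$-vector is \emph{simple} if it is a wedge product of $d$ vectors. The contraction
with a form $\Omega$ is given by
$\langle\tau\ct\Omega,\psi\rangle=\langle\tau,\Omega\wedge\psi\rangle$. For a simple
$\tau\neq0$, we have $\tau\ct\Omega=0$ exactly when $\Omega$ vanishes on the plane of
$\tau$. For $f:\R^n\to\Lambda_d$ we put $\dv f=\sum_i\partial_if\ct dz_i$, so that
$\int\langle\dv f,\psi\rangle=-\int\langle f,d\psi\rangle$ for test forms $\psi$. The
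$\mathcal{C}^m$ norm is $\|\cdot\|_m$ and the H\"older norm is $\|\cdot\|_{0,\alpha}$.
Constants $C$ may vary between lines, and their dependence is stated in each proof.

\section{Preparatory statements}\label{sec_prep}

In any dimension, $\phi_l$ denotes a standard mollifier: smooth, radial, nonnegative, of
integral one and supported in $B_l$. The following bounds are taken from \cite{CDS}.

\begin{lemma}\label{lem_moll}
Let $\alpha\in(0,1)$ and $a,b\in\mathcal{C}^{0,\alpha}$. At distance larger than $l$ from
the boundary of their domain, there holds:
\begin{align*}
&|a*\phi_l-a|+l\,|\nabla(a*\phi_l)|\leq Cl^\alpha\|a\|_{0,\alpha},\\
&\big|\nabla\big((ab)*\phi_l-(a*\phi_l)(b*\phi_l)\big)\big|\leq
Cl^{2\alpha-1}\|a\|_{0,\alpha}\|b\|_{0,\alpha}.
\end{align*}
\end{lemma}

\noindent Call a linear map $L$ from $\Lambda_d$ into a fixed Euclidean space
\emph{admissible} if $L\tau\neq0$ for every simple $\tau\neq0$. The unit simple
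$d$-vectors form a compact set, so admissibility is an open condition. Let $\kappa_r$ be
the indicator function of $B_{3r}\subset\R^n$ divided by $|B_{3r}|$.

\begin{lemma}\label{lem_spread}
There is $C$ depending only on $n$ such that the following holds. For every compact set
$\mathcal{L}$ of admissible maps and every $\delta\in(0,\frac12]$ there is $K$ such that:
\begin{equation}\label{spread}
\begin{split}
\frac1{r^n}\int_{B_{\delta r}(y)}|f|\leq{}& C\delta^{d+1}(\kappa_r*|f|)(z)\\
&+K\Big(\kappa_r*|f|-|\kappa_r*f|+\kappa_r*\big(|Lf|+r|\dv f|\big)\Big)(z),
\end{split}
\end{equation}
for all $L\in\mathcal{L}$, $f\in\mathcal{C}^\infty(\R^n,\Lambda_d)$, $r>0$ and $|y-z|\leq r$.
\end{lemma}

\begin{proof}
By scaling we may take $r=1$ and $z=0$. Suppose that (\ref{spread}) fails with $K=i$ for
some $L_i,f_i,y_i$, for every $i\geq1$, and normalize $\fint_{B_3}|f_i|=1$. The left hand
side is at most $|B_3|$. Hence, with $\tau_i=\fint_{B_3}f_i$:
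$$|\tau_i|\to1,\qquad\int_{B_3}|L_if_i|+|\dv f_i|\to0.$$
Along a subsequence, $\tau_i\to\tau$, $L_i\to L\in\mathcal{L}$, $y_i\to y\in\bar B_1$, and
the measures $|f_i|\,dz$ converge weakly on $\bar B_3$ to a measure $\nu$ of mass $|B_3|$.
We have $|\tau|=1$ and $L\tau=0$, so $\tau$ is not simple. By the Cauchy-Schwarz inequality:
$$\Big(\fint_{B_3}\big|f_i-|f_i|\tau\big|\Big)^2\leq
\fint_{B_3}2\big(|f_i|-\langle f_i,\tau\rangle\big)=2-2\langle\tau_i,\tau\rangle\to0.$$
Thus $f_i\to\tau\nu$ and $\dv(\tau\nu)=0$ in the sense of distributions on $B_3$. This
means that $d\nu$ takes values in the space of covectors
$N=\{\zeta:\tau\ct\zeta=0\}$. Let $E\subset\R^n$ be the annihilator of $N$. Then
$\partial_e\nu=0$ in $B_3$ for all $e\in E$. Moreover $\tau\in\Lambda_dE$, so
$\dim E\geq d+1$, since $\tau$ is not simple.

The balls $\bar B_\delta(y+e)$ with $e\in E$, $|e|\leq1$ all have the same $\nu$-measure,
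and at least $c(n)\delta^{-d-1}$ of them are pairwise disjoint. Therefore:
$$\limsup_{i\to\infty}\int_{B_\delta(y_i)}|f_i|\leq\nu(\bar B_\delta(y))
\leq\frac{|B_3|}{c(n)}\delta^{d+1}.$$
This is a contradiction if $C>|B_3|/c(n)$.
\end{proof}

\section{The multiscale estimate}\label{sec_multi}

The next result is the analytic core of the paper. Its assumption (\ref{thin}) says that,
at scale $\rho$, the support of $f$ has dimension at most $d+\frac14$.

\begin{proposition}\label{prop_multi}
Let $\mathcal{L}$ be a compact set of admissible maps. There exist
$\sigma\in(0,\frac1{16}]$ and $C_*>0$, depending only on $n,d,\mathcal{L}$, such that the
following holds. Let $\rho\in(0,1)$ and $f\in\mathcal{C}_c^\infty(\R^n,\Lambda_d)$, and let
$\mu$ be a probability measure on $\R^n$ with:
\begin{equation}\label{thin}
\mu(B_\rho(z))\geq\rho^{d+1/4}\quad\mbox{ for all }\;z\in\supp f.
\end{equation}
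Let $L:\supp f\to\mathcal{L}$ be Lipschitz with constant $M$. Then:
\begin{equation}\label{multi}
\Big|\int f\Big|\leq C_*\Big(\|Lf\|_{L^1}+
\rho^\sigma\big((1+M)\|f\|_{L^1}+\|\dv f\|_{L^1}\big)\Big).
\end{equation}
\end{proposition}

\begin{proof}
The constants $C,C_0,C_1$ below depend only on $n$. The parameters
$\delta\in(0,\frac12]$ and $\beta\in(0,1]$ will be fixed in step 3, and $K$ is the
constant of Lemma \ref{lem_spread} for $\delta$ and $\mathcal{L}$.

\smallskip

{\bf 1. (Averages)} Put $\theta=\frac{1}{16(d+1)}$. Let $J\geq0$ be the largest integer
with $\delta^{-J}\rho\leq\rho^\theta$, and set $r_j=\delta^{j-J}\rho$. Then:
\begin{equation}\label{scales}
r_J=\rho,\qquad\delta\rho^\theta<r_0\leq\rho^\theta,\qquad J\leq\frac{|\log\rho|}{\log2}.
\end{equation}
Define $f_J=f$ and $f_j=\kappa_{r_j}*f_{j+1}$ for $0\leq j<J$. Thus $f_j=\Theta_j*f$,
where $\Theta_j=\kappa_{r_j}*\ldots*\kappa_{r_{J-1}}$ is a probability density supported
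in $\bar B_{6r_j}$. Denote:
\begin{align*}
&\Delta_j=\kappa_{r_j}*|f_{j+1}|-|f_j|\geq0,\\
&\mathcal{E}=|Lf|+12M\rho^\theta|f|+\rho^\theta|\dv f|,\qquad
\mathcal{E}_j=\Theta_j*\mathcal{E}.
\end{align*}
We claim that whenever $|y-z|\leq r_j$:
\begin{equation}\label{spread_j}
\frac1{r_j^n}\int_{B_{r_{j+1}}(y)}|f_{j+1}|\leq b_j(z),\qquad
b_j\doteq C\delta^{d+1}\kappa_{r_j}*|f_{j+1}|+K(\Delta_j+\mathcal{E}_j).
\end{equation}
If $\bar B_{6r_j}(z)$ misses $\supp f$, the left hand side is zero. Otherwise, choose
$z^*$ in their intersection and apply Lemma \ref{lem_spread} to $f_{j+1}$ and $L(z^*)$. On
$\bar B_{6r_j}(z)$ we have $|L(z^*)f|\leq|Lf|+12Mr_j|f|$, so that:
$$\kappa_{r_j}*\big(|L(z^*)f_{j+1}|+r_j|\dv f_{j+1}|\big)(z)\leq
\Theta_j*\big(|L(z^*)f|+r_j|\dv f|\big)(z)\leq\mathcal{E}_j(z).$$
This proves (\ref{spread_j}).

\smallskip

{\bf 2. (Weights)} For a parameter $\lambda\in[\rho^{1/8},\rho^{1/16}]$, define:
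$$s_j(z)=\frac{\lambda}{r_j^{d+1/2}}\int\Big(1+\frac{|z-y|}{r_j}\Big)^{-n-1}d\mu(y).$$
With $C_0=5^{n+1}$, these functions satisfy:
\begin{align}
&s_j(z)\leq C_0\,s_j(z')\quad\mbox{ for all }\;|z-z'|\leq4r_j,\label{w1}\\
&\frac1{r_j^n}\int_{B_{r_j}(z)}s_{j+1}\leq C\delta^{n-d-1/2}s_j(z).\label{w2}
\end{align}
The first bound is immediate. The second follows by scaling from:
$$\int_{B_1(z)}\Big(1+\frac{|x-y|}{\delta}\Big)^{-n-1}dx\leq C\delta^n(1+|z-y|)^{-n-1}.$$
To see this, integrate over all of $\R^n$ if $|z-y|\leq2$, and use $|x-y|\geq|z-y|/2$
otherwise. Further, (\ref{scales}) and (\ref{thin}) give:
\begin{equation}\label{ends}
s_0\leq\delta^{-d-1}\;\mbox{ on }\R^n,\qquad
s_J\geq2^{-n-1}\rho^{-1/8}\;\mbox{ on }\supp f.
\end{equation}
With the convex, decreasing function $\Psi(t)=(1+t)^{-\beta}$, we define the weighted masses:
$$I_j=\int|f_j|\,\Psi(s_j).$$

\smallskip

{\bf 3. (Comparing two consecutive scales)} Fix $j<J$ and put:
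$$q_j=-\Psi'(s_j/C_0)=\beta(1+s_j/C_0)^{-1-\beta}.$$
By (\ref{w1}), the values of $q_j$ at distance at most $4r_j$ differ by a factor of at most
$C_0^2$, and $\kappa_{r_j}*\Psi(s_j)\leq\Psi(s_j/C_0)$. By convexity:
$$\Psi(s_j/C_0)\leq\Psi(s_{j+1})+q_j\,(s_{j+1}-s_j/C_0).$$
Since $|f_j|=\kappa_{r_j}*|f_{j+1}|-\Delta_j$ and $\kappa_{r_j}$ is even, it follows that:
\begin{equation}\label{step}
I_j-I_{j+1}\leq\int|f_{j+1}|q_js_{j+1}-\frac1{C_0}\int|f_{j+1}|q_js_j-\int\Delta_j\Psi(s_j).
\end{equation}
We estimate the first term on the right. Use first the slow variation of $q_js_{j+1}$ on
balls of radius $r_{j+1}$, then (\ref{spread_j}) averaged over $z\in B_{r_j}(y)$, and
finally (\ref{w2}):
\begin{align*}
\int|f_{j+1}|q_js_{j+1}
&\leq C\delta^{-n}\int q_j(y)s_{j+1}(y)
\Big(\frac1{r_j^n}\int_{B_{r_{j+1}}(y)}|f_{j+1}|\Big)dy\\
&\leq C\delta^{-n}\int b_j(z)q_j(z)\Big(\frac1{r_j^n}\int_{B_{r_j}(z)}s_{j+1}\Big)dz
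\leq C\delta^{-d-1/2}\int b_jq_js_j.
\end{align*}
As $\kappa_{r_j}*(q_js_j)\leq C_0^3q_js_j$, the definition of $b_j$ yields:
\begin{equation}\label{step2}
\int|f_{j+1}|q_js_{j+1}\leq C_1\delta^{1/2}\int|f_{j+1}|q_js_j
+K'\int(\Delta_j+\mathcal{E}_j)q_js_j,
\end{equation}
where $K'=C_1K\delta^{-d-1/2}$. Note also that
$q_js_j\leq C_0\beta\,\Psi(s_j/C_0)\leq C_0^2\beta\,\Psi(s_j)$.

We now fix $\delta$ so that $C_1\delta^{1/2}\leq1/C_0$. This determines $K$ and $K'$. We
then fix $\beta$ so that $K'C_0^2\beta\leq1$. From (\ref{step}) and (\ref{step2}) we obtain:
\begin{equation}\label{mono}
I_j\leq I_{j+1}+K'\int\mathcal{E}_jq_js_j.
\end{equation}

\smallskip

{\bf 4. (Averaging in $\lambda$)} We sum (\ref{mono}) over $j$. Since $\int f_0=\int f$,
the bounds (\ref{ends}) give:
\begin{equation}\label{summed}
\Psi(\delta^{-d-1})\Big|\int f\Big|\leq C\rho^{\beta/8}\|f\|_{L^1}
+K'\sum_{j=0}^{J-1}\int\mathcal{E}_jq_js_j.
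\end{equation}
Only the factors $q_js_j$ depend on $\lambda$. Since $s_j$ is proportional to $\lambda$,
at every point there holds:
$$\int_{\rho^{1/8}}^{\rho^{1/16}}q_js_j\,\frac{d\lambda}{\lambda}
\leq C_0\int_0^\infty-\Psi'(t)\,dt=C_0.$$
The interval of integration has $d\lambda/\lambda$-measure $|\log\rho|/16$, and
$\|\mathcal{E}_j\|_{L^1}=\|\mathcal{E}\|_{L^1}$. By (\ref{scales}), the average of the last
term in (\ref{summed}) is therefore at most:
$$\frac{16K'C_0J}{|\log\rho|}\|\mathcal{E}\|_{L^1}\leq
\frac{16K'C_0}{\log2}\|\mathcal{E}\|_{L^1}.$$
This is (\ref{multi}) with $\sigma=\min\{\theta,\beta/8\}$.
\end{proof}

\section{The graph current and a proof of Theorem \ref{th_reg}}\label{sec_reg}

We treat the two systems together. A solution of (\ref{II}) solves (\ref{VK}) with $v=u$,
$w=0$ and $A=g/2$. So let $v$ take values in $\R^N$, where $N=k$ in the case of (\ref{MA})
and $N=d+k$ in the case of (\ref{II}). In the latter case we use normal coordinates at
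$x_0$, in which:
$$g(x_0)=\Id_d,\qquad\nabla g(x_0)=0,\qquad F_A(x_0)=\Riem(g)(x_0).$$

\begin{proof}[Proof of Theorem \ref{th_reg}]
{\bf 1. (The constraint)} Write the points of $\R^n=\R^d\times\R^{N\times d}$ as
$z=(x,p)$, where $p$ has columns $p_1,\ldots,p_d$. For a symmetric matrix field $B$, define
the one-forms:
$$\gamma_{ij}[B]=\sum_t(\partial_iB_{jt}-\partial_jB_{it})\,dx_t.$$
Direct calculation gives $d\gamma_{ij}[B](e_s,e_t)=-(F_B)_{ijst}$. For smooth $v,w$ it
also gives:
\begin{equation}\label{ident}
d\gamma_{ij}\Big[\frac12(\nabla v)^T\nabla v+\sym\nabla w\Big]
=-\sum_{a=1}^Nd\partial_iv^a\wedge d\partial_jv^a.
\end{equation}
Consider the family of forms:
$$\Omega^a=\sum_{i=1}^ddp_i^a\wedge dx_i,\qquad
\Omega_{ij}=\sum_{a=1}^Ndp_i^a\wedge dp_j^a+d\gamma_{ij}[A].$$
In the case of (\ref{II}), we add to it the one-forms:
$$\Omega'_{ij}=\langle p_j,dp_i\rangle-
\frac12\sum_s(\partial_ig_{sj}+\partial_sg_{ij}-\partial_jg_{is})\,dx_s.$$
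With $\Omega$ running over the whole family, define:
$$L(z)\tau=\Big(\langle\tau,dx_1\wedge\ldots\wedge dx_d\rangle,\;
\big(\tau\ct\Omega(z)\big)_\Omega\Big).$$

A $d$-plane is annihilated by all $\Omega^a,\Omega_{ij}$ at $z$ exactly when it satisfies
(\ref{gen}) with $R=F_A(x)$. The first component of $L$ vanishes on it exactly when its
projection to $\R^d$ is not onto. In the case of (\ref{MA}), the map $L$ depends only on
$x$, and by assumption it is admissible at $x_0$. It is therefore admissible on a set
$\mathcal{K}=\bar B\times\R^{k\times d}$, where $B$ is a small ball centered at $x_0$. We
take $\omega_0=B$.

In the case of (\ref{II}), let $z=(x_0,p)$ with $p^Tp=\Id_d$. The forms $\Omega'_{ij}(z)$
vanish on $(X,\Pi)$ exactly when the columns of $\Pi$ lie in the $k$-dimensional space
$(\mathrm{im}\,p)^\perp$. A nonzero simple vector in the kernel of $L(z)$ would thus give a
singular solution in codimension $k$. Hence $L$ is admissible on a compact neighbourhood
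$\mathcal{K}$ of $\{(x_0,p):p^Tp=\Id_d\}$. We choose $\omega_0$ so small that all $(x,p)$
with $x\in\omega_0$ and $p^Tp=g(x)$ lie in the interior of $\mathcal{K}$.

In both cases $L$ is Lipschitz on $\mathcal{K}$, and $\mathcal{L}=L(\mathcal{K})$ is a
compact set of admissible maps. Let $\sigma,C_*$ be as in Proposition \ref{prop_multi}, and set:
$$\epsilon=\frac{\sigma}{4d},\qquad\alpha=1-\epsilon.$$
None of these choices depends on the solution.

\smallskip

{\bf 2. (Mollification)} Let $v$ be a $\mathcal{C}^{1,\alpha}_{loc}$ solution on an open
set $\omega'\subset\omega_0$. Fix a nonnegative $\chi\in\mathcal{C}_c^\infty(\omega')$ and
an open set $\omega''$, with $\supp\chi\subset\omega''\Subset\omega'$. From now on,
constants $C,c$ may depend on $v$ and $\chi$, but not on the small parameter $l>0$. On
$\omega''$ define $v_l=v*\phi_l$, $w_l=w*\phi_l$ and:
$$G(x)=(x,\nabla v(x)),\qquad G_l(x)=(x,\nabla v_l(x)),\qquad
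\mathcal{D}_l=A-\frac12(\nabla v_l)^T\nabla v_l-\sym\nabla w_l.$$
By (\ref{VK}), we have
$\mathcal{D}_l=A-A*\phi_l+\frac12\big(((\nabla v)^T\nabla v)*\phi_l-(\nabla v_l)^T\nabla v_l\big)$.
Lemma \ref{lem_moll} then gives:
\begin{equation}\label{mollb}
\|G_l-G\|_0\leq Cl^{1-\epsilon},\qquad\|\nabla G_l\|_0\leq Cl^{-\epsilon},\qquad
\|\nabla\mathcal{D}_l\|_0\leq Cl^{1-2\epsilon}.
\end{equation}
The pullbacks of our forms satisfy:
\begin{equation}\label{pull}
G_l^*\Omega^a=0,\qquad G_l^*\Omega_{ij}=d\gamma_{ij}[\mathcal{D}_l],\qquad
|G_l^*\Omega'_{ij}|\leq C|\nabla\mathcal{D}_l|.
\end{equation}
The first identity is the symmetry of $\nabla^2v_l$, and the second is (\ref{ident}). The
last bound holds because $\langle\partial_jv_l,\partial_{is}v_l\rangle$ are the Christoffel
symbols of the first kind of $g-2\mathcal{D}_l$.

\smallskip

{\bf 3. (The field $f$)} Let $T$ be the $\Lambda_d$-valued measure on $\R^n$ defined by:
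$$T(\psi)=\int_{\omega''}\chi\,G_l^*\psi\quad\mbox{ for all continuous $d$-forms }\psi.$$
Put $\rho=l^{1/2}$ and $f=T*\phi_{\rho/2}$, with the convolution taken in $\R^n$. For a
smooth $(d-1)$-form $\psi$, Stokes' theorem gives $T(d\psi)=-\int d\chi\wedge G_l^*\psi$.
By (\ref{mollb}) we get:
\begin{equation}\label{mass}
\|f\|_{L^1}+\|\dv f\|_{L^1}\leq Cl^{-d\epsilon}.
\end{equation}

For small $l$, every $z\in\supp f$ is within distance $3\rho/4$ of a point $G(x)$ with
$x\in\supp\chi$. In particular $\supp f\subset\mathcal{K}$. Moreover, $G$ maps the ball
$B_{c\rho^{1/\alpha}}(x)$ into $B_\rho(z)$. Let $\mu$ be the image under $G$ of the
normalized Lebesgue measure on $\omega''$. Since $d/\alpha<d+\frac14$, for small $l$ we have:
$$\mu(B_\rho(z))\geq c\rho^{d/\alpha}\geq\rho^{d+1/4},$$
which is (\ref{thin}).

We now estimate $Lf$. Its first component is the mollification of the image of the measure
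$\chi\,dx$ under $G_l$, so it has $L^1$ norm $\int\chi$. Let $\Omega$ belong to our family
and let $\psi$ be a smooth form of complementary degree. Then (\ref{mollb}) and
(\ref{pull}), with one integration by parts in the case of $\Omega_{ij}$, give:
$$|(T\ct\Omega)(\psi)|=\Big|\int\chi\,G_l^*\Omega\wedge G_l^*\psi\Big|
\leq Cl^{1-(d+2)\epsilon}\|\psi\|_1.$$
Since $\|\psi*\phi_{\rho/2}\|_1\leq C\rho^{-1}\|\psi\|_0$, it follows by duality that:
$$\|(T\ct\Omega)*\phi_{\rho/2}\|_{L^1}\leq Cl^{1/2-(d+2)\epsilon}.$$
The coefficients of $\Omega$ are Lipschitz on $\mathcal{K}$ and the mass of $T$ is at most
$Cl^{-d\epsilon}$. Hence $f\ct\Omega$ differs from $(T\ct\Omega)*\phi_{\rho/2}$ by at most
$C\rho\,l^{-d\epsilon}$ in $L^1$. Altogether:
\begin{equation}\label{Lf}
\|Lf\|_{L^1}\leq\int\chi+Cl^{1/2-(d+2)\epsilon}.
\end{equation}

\smallskip

{\bf 4. (Conclusion)} We have
$\int f=\int\chi\,\partial_1G_l\wedge\ldots\wedge\partial_dG_l\,dx$. Up to sign, every
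number $\int\chi\,\partial_{ij}v_l^a$ is a component of this $d$-vector. Proposition
\ref{prop_multi}, together with (\ref{mass}) and (\ref{Lf}), yields:
$$\Big|\int\chi\,\partial_{ij}v_l^a\Big|\leq C_*\int\chi
+C\big(l^{1/2-(d+2)\epsilon}+l^{\sigma/2-d\epsilon}\big).$$
Both exponents of $l$ are positive. Letting $l\to0$, we get
$|\langle\partial_{ij}v^a,\chi\rangle|\leq C_*\int\chi$ for all nonnegative test functions
$\chi$. Thus $\partial_{ij}v^a\in L^\infty(\omega')$ and $|\partial_{ij}v^a|\leq C_*$.

Now $\nabla^2v_l\to\nabla^2v$ in $L^2_{loc}$, while
$F_A-\mathcal{G}(\nabla^2v_l)=F_{\mathcal{D}_l}\to0$ in distributions. So
$\mathcal{G}(\nabla^2v)=F_A$ almost everywhere. In the case of (\ref{II}), the tangential
part of $\nabla^2u$ is given almost everywhere by the Christoffel symbols of $g$, and its
normal part is $h$. By the coordinate formula for the curvature, the identity
$\mathcal{G}(\nabla^2u)=F_{g/2}$ then reads $\mathcal{G}(h)=\Riem(g)$.
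\end{proof}

\section{Generalized solutions and a proof of Theorem \ref{th_obs}}\label{sec_obs}

Given $R\in\mathcal{R}_d$ and $\xi\in\R^d$, call a subspace $E\subset\R^d$
\emph{$\xi$-isotropic} if $R(X,Y,\xi,\cdot)=0$ for all $X,Y\in E$. Such subspaces were
used by Agaoka and Kaneda \cite{AK} to bound the codimension of smooth immersions. The
first step of the next proof is Moore's argument for flat bilinear forms \cite{Moore}.

\begin{lemma}\label{lem_gen}
Let $P$ be a generalized solution for $R$ in codimension $k<d$. Let $W\subset\R^d$ be its
projection and $m=\dim W$. Then $m\geq d-k$, and:
\begin{itemize}
\item[(i)] there is a bilinear map $h:W\times\R^d\to\R^{k-d+m}$, symmetric on
$W\times W$, such that for all $X,Y,X'\in W$ and $\eta\in\R^d$:
\begin{equation}\label{partial}
R(X,Y,X',\eta)=\langle h(X,X'),h(Y,\eta)\rangle-\langle h(X,\eta),h(Y,X')\rangle,
\end{equation}
\item[(ii)] for all $\xi$ in an open dense subset of $\R^d$, the space $W$ contains a
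$\xi$-isotropic subspace of dimension $d-k$.
\end{itemize}
\end{lemma}

\begin{proof}
The space $Z=\{\zeta:(0,\zeta)\in P\}$ has dimension $d-m$. By (\ref{gen}), for all
$\zeta\in Z$ and $(X,\Pi)\in P$:
\begin{equation}\label{vert}
\zeta X=0,\qquad\langle\zeta\xi,\Pi\eta\rangle=\langle\zeta\eta,\Pi\xi\rangle.
\end{equation}
Let $\xi$ belong to the open dense set on which $\dim Z\xi$ is maximal. We claim that
$\zeta\mapsto\zeta\xi$ is injective on $Z$. If $\zeta\xi=0$, then
$\zeta\eta\in Z(\xi+t\eta)$ for all $\eta$ and all $t\neq0$. By maximality these spaces
converge to $Z\xi$ as $t\to0$, so $\zeta\eta=\zeta'\xi$ for some $\zeta'\in Z$. Then:
$$|\zeta\eta|^2=\langle\zeta\eta,\zeta'\xi\rangle=\langle\zeta\xi,\zeta'\eta\rangle=0,$$
and the claim follows. In particular $d-m=\dim Z\xi\leq k$.

Let $\pi$ be the orthogonal projection of $\R^k$ onto $(Z\xi)^\perp$, a space of dimension
$k-d+m$. Choose a linear map $X\mapsto\Pi_X$ on $W$ with $(X,\Pi_X)\in P$, and put
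$h(X,\eta)=\pi\Pi_X\eta$. By (\ref{vert}), we have $\Pi_XX'\perp Z\xi$ for $X'\in W$. So
(\ref{partial}) follows from (\ref{gen}), which proves (i).

For (ii), the space $\{(X,\Pi)\in P:\Pi\xi=0\}$ has dimension at least $d-k$. By the claim
it projects injectively into $W$, and by (\ref{gen}) its image is $\xi$-isotropic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_obs}]
{\bf 1. (Reduction to algebra)} It suffices to take $k=d-2$. Let $\Sigma_d$ be the set of
all $R\in\mathcal{R}_d$ that have a generalized solution in this codimension. It is closed,
because the Grassmannian is compact. If the curvature at $x_0$ lies outside $\Sigma_d$,
then it is $k$-nondegenerate, and the Gauss equations have no solution at any point near
$x_0$. Theorem \ref{th_reg} then excludes $\mathcal{C}^{1,\alpha}$ solutions. It remains to
show that $\Sigma_d$ contains no negatively curved tensor, and that it has measure zero
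for $d\geq4$.

\smallskip

{\bf 2. (Negative curvature)} We use Otsuki's argument \cite{Otsuki}. Let $R\in\Sigma_d$,
and let $W$, $m\geq2$ and $h$ be as in Lemma \ref{lem_gen}, so that $h$ takes values in
$\R^{m-2}$. Let $X$ minimize $|h(X,X)|$ on the unit sphere of $W$. There is a unit vector
$Y\in W$ with $Y\perp X$ and $h(X,Y)=0$. The function
$t\mapsto|\cos^2t\,h(X,X)+\sin^2t\,h(Y,Y)|^2$ is minimal at $t=0$, and therefore:
$$R(X,Y,X,Y)=\langle h(X,X),h(Y,Y)\rangle\geq|h(X,X)|^2\geq0.$$

\smallskip

{\bf 3. (Generic curvature)} Fix $2\leq m\leq d$ and a subspace $W$ of dimension $m$. The
restrictions of algebraic curvature tensors to $W^3\times\R^d$ form a linear space of dimension:
$$\frac{m^2(m^2-1)}{12}+(d-m)\frac{m(m^2-1)}{3}.$$
The right hand side of (\ref{partial}) is invariant under $O(m-2)$, which acts freely on
generic $h$. So the restrictions of this form make up a semialgebraic set of dimension at most:
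$$(m-2)\Big(\frac{m(m+1)}2+m(d-m)\Big)-\frac{(m-2)(m-3)}2.$$
The subspace $W$ depends on $m(d-m)$ parameters. Hence the tensors $R$ for which
(\ref{partial}) is solvable on some $W$ of dimension $m$ form a semialgebraic set of
codimension at least:
$$\frac{m(m+1)(m-3)(m-4)}{12}+\frac{(m-2)(m-3)}2+\frac{m(m-1)(m-2)(d-m)}3.$$
This number equals $1$ for $m=2$ and $2(d-3)$ for $m=3$, and it is positive for $m\geq4$.
Thus $\Sigma_d$ has measure zero when $d\geq4$.
\end{proof}

\section{Generic second fundamental forms and a proof of Theorem \ref{th_rig}}\label{sec_rig}

In this section $1\leq k\leq d-3$, and $m=d-k\geq3$. For a symmetric bilinear map
$\bar h:\R^d\times\R^d\to\R^k$, isotropy refers to $R=\mathcal{G}(\bar h)$. The space
$N(\xi)=\ker\bar h(\xi,\cdot)$ is always $\xi$-isotropic.

\begin{lemma}\label{lem_generic}
For all $\bar h$ outside a proper algebraic subset, there holds:
\begin{itemize}
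\item[(a)] for all $\xi$ in an open dense subset of $\R^d$, we have $\dim N(\xi)=m$, and
$N(\xi)$ is the only $\xi$-isotropic subspace of dimension $m$,
\item[(b)] the set of $\xi\in\mathbb{C}^d$ for which $\bar h(\xi,\cdot)$ has rank less
than $k$ has complex codimension at least two.
\end{itemize}
\end{lemma}

\begin{proof}
{\bf 1. (The equations of isotropy)} Fix $\xi\neq0$ and a surjective linear map
$b:\R^d\to\R^k$ with $b\xi\neq0$. The maps $\bar h$ with $\bar h(\xi,\cdot)=b$ form an
affine space $\mathcal{H}$, modelled on the symmetric bilinear maps on $\R^d/\R\xi$.

Let $E\neq\ker b$ be a subspace of dimension $m$, and $i=\dim bE\in[1,m]$. Choose a basis
$X_1,\ldots,X_i,Y_1,\ldots,Y_{m-i}$ of $E$ with $bY_s=0$. The vectors $bX_a$ are linearly
independent. In terms of the scalar forms $h^a=\langle bX_a,\bar h\rangle$, $a\leq i$, the
space $E$ is $\xi$-isotropic exactly when:
\begin{equation}\label{iso}
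h^a(Y_s,\eta)=0,\qquad h^a(X_{a'},\eta)=h^{a'}(X_a,\eta)
\quad\mbox{ for all }\;a,a',s\;\mbox{ and }\;\eta\in\R^d.
\end{equation}
These are affine equations on $\mathcal{H}$. For each $\eta$, their number is:
$$c=i(m-i)+\binom i2=\frac{i(2m-i-1)}2\geq i,$$
where we used $m\geq3$. We show that the rank of their linear part exceeds the number of
parameters on which $E$ depends.

\smallskip

{\bf 2. (The case $\xi\notin E$)} Such spaces $E$ depend on $i(m-i)+ik$ parameters. They
embed in $\R^d/\R\xi$, with a complement of dimension $k-1$. Taking $\eta$ in a basis of
this complement gives $(k-1)c\geq(k-1)i$ independent equations. Taking $\eta\in E$ gives
equations on the remaining unknowns $h^a|_{E\times E}$, and the solutions of their
homogeneous version are the totally symmetric $3$-tensors on $\R^i$. So it suffices to check that:
$$i\binom{m+1}2-\binom{i+2}3>i(m-i+1).$$
After division by $i$, the difference of the two sides is concave in $i$. It equals
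$\frac{m(m-1)}2-1$ at $i=1$ and $\frac{m^2-1}3-1$ at $i=m$. Both numbers are positive.

\smallskip

{\bf 3. (The case $\xi\in E$)} Such spaces $E$ depend on $i(m-i)+(i-1)k$ parameters. We
take $X_1=\xi$. Taking $\eta$ in a basis of a complement of $E$ gives $kc\geq ki$
equations. They remain independent: for $a=1<a'$, the linear part of the second equation in
(\ref{iso}) is $h^1(X_{a'},\eta)$. The equations $h^a(Y_s,Y_s)=0$ add $i(m-i)$ to the rank,
which thus again exceeds the number of parameters.

\smallskip

{\bf 4. (Conclusion)} By steps 2 and 3, the maps $\bar h\in\mathcal{H}$ that have a second
$\xi$-isotropic subspace of dimension $m$ form a semialgebraic set of positive codimension.
By Fubini's theorem, the semialgebraic set of pairs $(\bar h,\xi)$ at which the assertion
in (a) fails has measure zero. It is therefore contained in the zero set of a nonzero
polynomial $q(\bar h,\xi)$. Property (a) holds whenever $q(\bar h,\cdot)\not\equiv0$.

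The set in (b) is an algebraic cone. It has codimension at least two as soon as it meets
the plane $\mathbb{C}e_1+\mathbb{C}e_2$ only at the origin. This is a Zariski open condition
on $\bar h$, because $\mathbb{CP}^1$ is complete. It holds for the map with components
$\bar h^a=\sym(e_1\otimes e_{a+2}+e_2\otimes e_{a+3})$, $a=1\ldots k$.
\end{proof}

\noindent We define $\mathcal{U}$ as the interior of the set of all $\bar h$ that satisfy
(a) and (b). It is open, dense and invariant under $GL(d)\times O(k)$.

\begin{lemma}\label{lem_unique}
Let $\bar h\in\mathcal{U}$. Then:
\begin{itemize}
\item[(i)] $\mathcal{G}(\bar h)$ is $k$-nondegenerate,
\item[(ii)] if $h$ takes values in $\R^k$ and $\mathcal{G}(h)=\mathcal{G}(\bar h)$, then
$h=Q\bar h$ for a unique $Q\in O(k)$,
\item[(iii)] if $Q_X$ are linear maps on $\R^k$, depending linearly on $X\in\R^d$, with
$Q_X\bar h(\xi,Y)=Q_Y\bar h(\xi,X)$ for all $X,Y,\xi$, then $Q_X=0$ for all $X$.
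\end{itemize}
\end{lemma}

\begin{proof}
Let $B(\xi)$ be a covector that is a homogeneous polynomial in $\xi$ of degree
$r\in\{0,1\}$. Suppose that $B(\xi)$ vanishes on $N(\xi)$ for all $\xi$ in a nonempty open
subset of $\R^d$. Then $B(\xi)\wedge\bar h^1(\xi,\cdot)\wedge\ldots\wedge\bar h^k(\xi,\cdot)$
vanishes on that set, and hence on $\mathbb{C}^d$. So, away from the set in (b):
$$B(\xi)=\sum_{a=1}^kc_a(\xi)\,\bar h^a(\xi,\cdot),$$
with holomorphic coefficients $c_a$, homogeneous of degree $r-1$. By (b) and the second
Riemann extension theorem, the $c_a$ are entire. They vanish if $r=0$ and are constant if
$r=1$. The case $r=0$ shows that:
\begin{equation}\label{span}
\mbox{the spaces $N(\xi)$, with $\xi$ in any nonempty open set, span $\R^d$.}
\end{equation}

Let $W$ be the projection of a generalized solution. By Lemma \ref{lem_gen} (ii) and by
(a), it contains $N(\xi)$ for an open dense set of $\xi$. So $W=\R^d$ by (\ref{span}),
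which proves (i).

In (ii), the space $\ker h(\xi,\cdot)$ is $\xi$-isotropic and has dimension at least $m$.
For $\xi$ as in (a), it therefore equals $N(\xi)$. The case $r=1$, applied to each
component of $h$, gives $h=Q\bar h$ for some matrix $Q$. This matrix is unique, because
$\bar h(\xi,\cdot)$ is onto. For $X\in N(\xi)$, the equation
$\mathcal{G}(h)=\mathcal{G}(\bar h)$ at $(X,Y,\xi,\eta)$ reads:
$$\big\langle(Q^TQ-\Id_k)\bar h(X,\eta),\bar h(Y,\xi)\big\rangle=0.$$
Since $Y$ is arbitrary, $(Q^TQ-\Id_k)\bar h(X,\eta)=0$. By (\ref{span}) this holds for all
$X,\eta$, so $Q^TQ=\Id_k$.

In (iii), take $\xi$ as in (a) and $X\in N(\xi)$. Then $Q_X$ vanishes on the image of
$\bar h(\xi,\cdot)$, which is $\R^k$. We conclude by (\ref{span}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_rig}]
{\bf 1. (Isometric immersions)} By Lemma \ref{lem_unique} (i), Theorem \ref{th_reg}
applies at $x_0$. We shrink $\omega_0$ so that the second fundamental form $\bar h$ of
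$\bar u$ lies in $\mathcal{U}$ throughout $\omega_0$. Let $u$ be a
$\mathcal{C}^{1,\alpha}_{loc}$ solution on a connected open subset. Then $u$ is
$\mathcal{C}^{1,1}_{loc}$ and $\mathcal{G}(h)=\mathcal{G}(\bar h)$ almost everywhere. The
two immersions have the same metric and the same Christoffel symbols. By Lemma
\ref{lem_unique} (ii), there is a measurable field $Q$ with values in $O(d+k)$ such that
almost everywhere:
$$\partial_iu=Q\,\partial_i\bar u,\qquad\partial_{ij}u=Q\,\partial_{ij}\bar u.$$
Since $\bar u$ is smooth, we may differentiate these identities in the sense of
distributions. The distributions $Q_s=\partial_sQ$ satisfy:
$$Q_s\,\partial_i\bar u=0,\qquad Q_s\,\partial_{ij}\bar u=Q_j\,\partial_{is}\bar u.$$
This is a linear algebraic system with smooth coefficients. At every point it has only the
zero solution: the first equations make $Q_s$ vanish on the tangent space, and Lemma
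\ref{lem_unique} (iii) makes it vanish on the normal space. The system therefore has a
smooth left inverse, so $\nabla Q=0$ and $u=Q\bar u+c$.

\smallskip

{\bf 2. (The Monge-Amp\`ere system)} In the same way, $\nabla^2v=Q\nabla^2\bar v$ almost
everywhere, for a measurable field $Q$ with values in $O(k)$. Differentiation gives
$Q_s\,\partial_{ij}\bar v=Q_j\,\partial_{is}\bar v$. By Lemma \ref{lem_unique} (iii) the
field $Q$ is constant, and hence $v-Q\bar v$ is affine.
\end{proof}

\end{document}
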